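\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{mainTheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\II}{\mathit{II}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Centralizer dichotomy near toral automorphisms]{The centralizer dichotomy for perturbations of irreducible toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an irreducible ergodic automorphism of a torus of any dimension, with center of dimension at most two. We prove that every smooth diffeomorphism $C^1$-close to $L$ either has virtually trivial centralizer or is smoothly conjugate to $L$. No invariant volume and no further condition on the eigenvalues is assumed. For a center of any dimension $c>0$ we obtain a smooth conjugacy whenever the centralizer acts on homology with rank greater than $c/2$, which includes the case of maximal rank. We also prove $C^1$ local rigidity of irreducible higher rank abelian actions by automorphisms.
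\end{abstract}

\maketitle

\section{Introduction}

The smooth centralizer $Z^\infty(f)$ of a diffeomorphism $f$ is the group of $C^\infty$ diffeomorphisms commuting with $f$. It is \emph{virtually trivial} if the iterates of $f$ have finite index in it. A $C^1$-generic diffeomorphism commutes only with its iterates \cite{BCW}, and near an algebraic system one expects extra symmetries to occur only for algebraic reasons. The model case is a hyperbolic $L\in\GL(d,\Z)$ that is \emph{irreducible}, meaning that its characteristic polynomial is irreducible over $\mathbb{Q}$. By the theorem of F.~Rodriguez Hertz and Wang \cite{RHW}, a $C^1$-small perturbation of such an $L$ has virtually trivial centralizer unless it is smoothly conjugate to $L$. The corresponding problem for partially hyperbolic systems was introduced by Damjanovi\'c, Wilkinson and Xu \cite{DWX}, and a general program is laid out in \cite{DWWX}.

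Sandfeldt \cite{Sa} studied volume preserving perturbations of irreducible ergodic automorphisms with two-dimensional center. He proved the dichotomy for $d=4$, and for $d=6$ when no eigenvalue is real. In higher dimensions he obtained a smooth conjugacy in three situations. In the first, the centralizer has maximal rank and no three eigenvalues share a modulus. In the second, its rank exceeds $(d-2)/2$, the eigenvalues off the unit circle are real, and the perturbation is $C^5$-small. In the third, the centralizer is not virtually trivial, the perturbation is symplectic and $C^5$-small, and those eigenvalues are real and widely spaced. He asked whether the dichotomy holds in every dimension. More recently Petkovi\'c \cite{Pe}, building on Argentieri and Ulliana \cite{AU}, computed the topological centralizer of $C^{22}$-small conservative perturbations that are not accessible.

We answer Sandfeldt's question and remove all of these extra hypotheses, including the preservation of volume. Below, ``$f$ is $C^1$-close to $L$'' means that $f$ is a $C^\infty$ diffeomorphism in a $C^1$-neighbourhood of $L$ that depends only on $L$.

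\begin{mainTheorem}\label{T:A}
Let $L\in\GL(d,\Z)$ be irreducible and ergodic, with at most two eigenvalues on the unit circle. If $f$ is $C^1$-close to $L$, then
\begin{enumerate}[label=(\roman*)]
\item either $Z^\infty(f)$ is virtually trivial,
\item or $f$ is $C^\infty$-conjugate to $L$.
\end{enumerate}
\end{mainTheorem}

The rigidity statement extends to centers of any dimension. Let $Z_{\rm Aut}(L)$ be the centralizer of $L$ in $\GL(d,\Z)$, and let $Z_*(f)\le Z_{\rm Aut}(L)$ be the image of $Z^\infty(f)$ under the action on homology.

\begin{mainTheorem}\label{T:B}
Let $L\in\GL(d,\Z)$ be irreducible, ergodic and not hyperbolic. If $f$ is $C^1$-close to $L$ and $Z_*(f)$ has finite index in $Z_{\rm Aut}(L)$, then $f$ is $C^\infty$-conjugate to $L$.
\end{mainTheorem}

\subsection{Main results}

From now on $L$ is irreducible and ergodic, and $c>0$ is the number of its eigenvalues on the unit circle.

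\begin{theorem}\label{T:rank}
If $f$ is $C^1$-close to $L$ and $\operatorname{rank}Z_*(f)>c/2$, then $f$ is $C^\infty$-conjugate to $L$.
\end{theorem}

Let $x_0$ be the fixed point of $f$ near $0$. We call $f$ \emph{flat} if, in the universal cover, no path made of stable and unstable arcs joins $x_0$ to a different point of its center leaf. This holds, for instance, when the stable and unstable foliations are jointly integrable.

\begin{theorem}\label{T:flat}
Let $f$ be $C^1$-close to $L$ and flat. Then $f$ is conjugate to $L$ by a bi-H\"older homeomorphism $H$ that is a $C^\infty$ diffeomorphism on each center leaf. If $Z^\infty(f)$ is not virtually trivial, then $H$ is a $C^\infty$ diffeomorphism.
\end{theorem}

\begin{theorem}\label{T:acc}
If $c=2$ and $f$ is $C^1$-close to $L$, then $f$ is accessible or flat. In both cases $Z^\infty(f)\to Z_*(f)$ has finite kernel.
\end{theorem}

For $c=2$ and volume preserving $f$, the alternative between accessibility and conjugacy is due to Rodriguez Hertz \cite{RH}, see also \cite{AU,Pe}. Those proofs use KAM theory and need $C^5$- or $C^{22}$-small perturbations. Finiteness of the kernel was proved for volume preserving $f$ in \cite{Sa}.

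\begin{proof}[Proof of Theorems \ref{T:A} and \ref{T:B}]
The hyperbolic case of Theorem \ref{T:A} is contained in \cite{RHW}, so let $c=2$. If $Z_*(f)$ has rank one, then $Z^\infty(f)$ is virtually trivial by Theorem \ref{T:acc}. Otherwise Theorem \ref{T:rank} applies. Theorem \ref{T:B} follows from Theorem \ref{T:rank} because $Z_{\rm Aut}(L)$ has rank at least $c/2+1$, see Section \ref{S:linear}.
\end{proof}

The method also applies to actions.

\begin{theorem}\label{T:local}
Let $\rho\colon\Z^k\to\GL(d,\Z)$ be a homomorphism whose image contains $L$ and has rank at least two. Every $C^\infty$ action of $\Z^k$ on $\T^d$ whose generators are sufficiently $C^1$-close to those of $\rho$ is $C^\infty$-conjugate to $\rho$.
\end{theorem}

This is new when $\rho$ has no hyperbolic element. The theorem of Damjanovi\'c and Katok \cite{DK} covers such actions, and reducible ones as well, but it requires closeness in $C^l$ for a large $l$.

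\begin{remark}
We expect Theorem \ref{T:A} to hold for every $c$, but we do not prove this. For $c\ge4$ and $f$ not flat, our results leave open the cases $2\le\operatorname{rank}Z_*(f)\le c/2$, and also the finiteness of the kernel of $Z^\infty(f)\to Z_*(f)$.
\end{remark}

\subsubsection{Strategy of proofs}

The coordinates of \cite{Sa} turn the stable and unstable foliations into actions of vector spaces. We study the group $\cN$ that these actions generate. As observed in \cite{RH}, a word with boundedly many letters of length at most $R$ drifts along the center by $O(\log R)$ and distorts it by at most a small power of $R$. This loss is small enough for counting arguments in $\Z^d$ to work. They show that if $\cN$ is two-step nilpotent on the orbit of $x_0$, then $\cN$ is abelian and $f$ is conjugate to $L$. This step replaces KAM theory.

An element $g$ of the centralizer need not be close to a linear map, so we look at its center exponents at $x_0$. If the rank exceeds $c/2$, we can make them all small or all negative. In the negative case a topological argument shows that $x_0$ attracts its whole center leaf, and flatness follows. In the small case $\cN$ splits into two commuting parts, as in the method of Lyapunov cycles \cite{DK05}. We approximate each part by the other, using the pigeonhole principle for jets, and deduce nilpotency. Obtaining algebraic structure from the group generated by Lyapunov flows is an idea of Spatzier and Vinhage \cite{SV}, although our argument is different. Finally, smoothness of the conjugacy comes from quantitative equidistribution, in the spirit of \cite{FKS,RHW}.

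\subsubsection{Structure of paper}

Section \ref{S:back} contains background, and Section \ref{S:flows} introduces $\cN$. Section \ref{S:conj} constructs the conjugacy. Section \ref{S:two} proves Theorem \ref{T:acc}. Section \ref{S:large} derives flatness from a large centralizer. Section \ref{S:smooth} proves smoothness and completes the proofs of Theorems \ref{T:rank}, \ref{T:flat} and \ref{T:local}. The arithmetic facts that we use are proved in Appendix \ref{S:app}.

\section{Definitions and background}\label{S:back}

\subsection{Automorphisms of the torus}\label{S:linear}

Write $\R^d=E_1\oplus\dots\oplus E_N$ for the splitting into minimal $L$-invariant subspaces, which are lines or planes. We choose an inner product in which they are orthogonal and $L$ is conformal on each. They group into the stable, center and unstable spaces $E^s,E^c,E^u$, and we put $E^{su}=E^s\oplus E^u$. Components of a vector $x$ are written $x^i$, $x^c$, $x^{su}$ and so on. The space $E^c$ is a sum of $c/2$ planes. By Kronecker's theorem $E^s,E^u\ne0$, so $N\ge c/2+2$.

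The group $Z_{\rm Aut}(L)$ lies in the field $\mathbb{Q}[L]$. Hence each of its elements $M$ acts on $E_i$ as a similarity, of ratio $e^{\chi_i(M)}$, and is ergodic if it has infinite order. By Dirichlet's unit theorem, $\chi=(\chi_1,\dots,\chi_N)$ has finite kernel and its image is a discrete group of rank $N-1$. We set
\[
\gamma=(d-c)/c .
\]

\begin{lemma}\label{L:arith}
\begin{enumerate}[label=(\roman*)]
\item For $0\ne n\in\Z^d$ we have $|n^i|\ge|n|^{-d}/C$ for all $i$, and $|n^c|\ge|n|^{-\gamma}/C$.
\item Let $Q_R$ be the cube $[0,R]^{\dim E_j}\subset E_j$. If $\varphi$ is $\theta$-H\"older on $\T^d$, then its average over $y+Q_R$ differs from $\int\varphi$ by at most $C\norm{\varphi}_\theta R^{-\kappa}$, where $\kappa=\kappa(d,\theta)>0$. Moreover, for some $A=A(d)$ and all $t\le1$, the cube $Q_R$ is $t$-dense in $\T^d$ when $R\ge Ct^{-A}$.
\item An element of $Z_{\rm Aut}(L)$ is either an isometry of $E^c$ or hyperbolic on $E^c$.
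\end{enumerate}
\end{lemma}

\subsection{Perturbations}

Let $f$ be $C^1$-close to $L$. After conjugating by a small translation we assume $x_0=0$. Since $f$ has finitely many fixed points, the group
\[
Z_0=\{g\in Z^\infty(f):g(0)=0\}
\]
has finite index in $Z^\infty(f)$. We always work in $\R^d$. We write $F$ and $G$ for the lifts of $f$ and $g\in Z_0$ that fix $0$. These lifts commute. We write $M$ for the matrix induced by $g$, and put $\chi(g)=\chi(M)$.

A foliation of $\R^d$ has \emph{uniformly $C^r$ leaves} if, in the ball of a fixed radius about any point, the leaf through that point is a graph of bounded $C^r$ norm over its tangent space. The following facts are standard, see \cite{HPS}, \cite{PSW} and \cite[Section 2]{RH}.

\begin{theorem}\label{T:HPS}
Given $\beta>0$ and $r\ge1$, the following holds if $f$ is close enough to $L$. There is an invariant splitting $E^s_f\oplus E^c_f\oplus E^u_f$ close to that of $L$, with
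\[
\norm{DF^k|_{E^c_f}}\le Ce^{\beta|k|},\qquad k\in\Z .
\]
There are invariant foliations $W^s,W^u,W^c,W^{cs},W^{cu}$ tangent to the corresponding bundles. Their leaves are graphs of small slope over the corresponding linear spaces. Each leaf of $W^u$ meets each leaf of $W^{cs}$ exactly once, and likewise for $W^s$ and $W^{cu}$. The leaves of $W^s$ and $W^u$ are uniformly $C^\infty$ and depend H\"older continuously on the point, with an exponent depending only on $L$. The other leaves are uniformly $C^r$. They are uniformly $C^\infty$ if $DF^{\pm k}$ grows subexponentially on $E^c_f$.
\end{theorem}

We identify each center leaf with $E^c$ by projection. We write $W=W^c(0)$.

\subsection{Conventions on constants}

A constant is \emph{structural} if it depends only on $L$. The letters $A,B,\ell,r,\theta$ denote positive structural constants, and $A$ and $\theta$ may change from line to line. The constant $C$ may depend on $f$ and on the other data fixed in an argument, but not on the parameter that tends to infinity. For a large parameter $R$ we write
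\[
X\preceq Y\quad\text{if}\quad X\le CR^{A\beta}\,Y .
\]
Thus $\log R\preceq1$, and the relation is unchanged if $R$ is replaced by a structural power of $R$. Only finitely many structural constants occur in the paper, and \emph{$\beta$ is chosen after all of them}. Hence every exponent $A\beta$ is as small as we need.

\subsection{Three classical results}

\emph{Campanato's criterion} \cite{Ca}. Suppose that a bounded map on a ball is, on every ball of radius $\varrho$, within $C\varrho^{r+1/2}$ of a polynomial of degree at most $r$. Then it is $C^{r}$, with a norm controlled by $C$ and its supremum.

\emph{Journ\'e's lemma} \cite{Jo}. A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is uniformly $C^\infty$.

\emph{Hyperbolicity of cocycles} \cite{SS,Se}. Consider a continuous linear cocycle over a transitive homeomorphism of a compact metric space. If no nonzero vector has a bounded two-sided orbit, then the cocycle is uniformly hyperbolic.

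\section{Flows along invariant foliations}\label{S:flows}

We use the partial Franks--Manning coordinates of \cite[Section 3]{Sa}:
\[
\Phi^u(x)=\lim_{k\to\infty}L^{-k}(F^kx)^u,\qquad \Phi^s(x)=\lim_{k\to\infty}L^{k}(F^{-k}x)^s,\qquad \Phi=\Phi^u+\Phi^s .
\]

\begin{lemma}\label{L:Phi}
The map $\Phi(x)-x^{su}$ is $\Z^d$-periodic and $\theta$-H\"older, and $\Phi G=M\Phi$ for $g\in Z_0$. The fibers of $\Phi$ are the center leaves. The map $\Phi^u$ sends each unstable leaf homeomorphically onto $E^u$, and $\Phi^s$ is constant on it. The symmetric statement holds for stable leaves.
\end{lemma}

\begin{proof}
Since $F-L$ is periodic and Lipschitz, the limits converge geometrically, and this gives the first claim. As $L$ is hyperbolic on $E^{su}$, no other map at bounded distance from $\Phi$ satisfies $\Phi F=L\Phi$. Hence $M^{-1}\Phi G=\Phi$.

Points of one $W^{cs}$-leaf separate at rate at most $e^{\beta k}$, so $\Phi^u$ is constant on that leaf. For distinct points of one unstable leaf, the $E^u$-components of the iterates separate without bound, so $\Phi^u$ is injective there. On an unstable leaf, $\Phi^u$ is at bounded distance from the projection to $E^u$, so it is a homeomorphism onto $E^u$. By the product structure, the fibers of $\Phi^u$ are the leaves of $W^{cs}$. The same argument applies to $\Phi^s$.
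\end{proof}

For $v\in E^u$, let $\phi_v(x)$ be the point of $W^u(x)$ with $\Phi(\phi_vx)=\Phi(x)+v$. For $v\in E^s$, define $\phi_v$ in the same way using $W^s(x)$. We call such a map a \emph{leg} of length $|v|$. This gives actions of $E^u$ and of $E^s$ that permute the center leaves and commute with the translations $\tau_n(x)=x+n$, $n\in\Z^d$. Each $G$ preserves $W^u$ and $W^s$, because these foliations are characterized by rates of convergence under $F^{\mp1}$. Therefore
\begin{equation}\label{E:equiv}
G\phi_vG^{-1}=\phi_{Mv}.
\end{equation}

Let $\cN$ be the group generated by the legs. Let $\cN(\ell,R)$ be the set of products of at most $\ell$ legs of length at most $R$, and let $\cN(\ell)=\bigcup_R\cN(\ell,R)$. For $\omega\in\cN$ we have $\Phi\omega=\Phi+\sigma(\omega)$, where $\sigma(\omega)$ is the sum of the vectors of its legs. Elements of the normal subgroup $\cH=\ker\sigma$ are called \emph{loops}. Loops preserve every center leaf. Multiplying the vectors of all legs by $t\in[0,1]$ joins a loop to the identity through loops, so the orbits of $\cH$ are path connected. We put
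\[
O=\cH\cdot0\subset W .
\]
Thus $f$ is flat if and only if $O=\{0\}$.

For $y\in\R^d$ let $\psi_y=\phi_{y^u}\phi_{y^s}$. Every point of $\R^d$ is uniquely of the form $\psi_yz$ with $y\in E^{su}$ and $z\in W$. As in \cite{RH}, we consider the maps
\[
T_n=\psi_n^{-1}\tau_n,\qquad n\in\Z^d .
\]
They preserve every center leaf and normalize $\cH$. They satisfy $T_nT_m\in\cH T_{n+m}$ and $GT_nG^{-1}=T_{Mn}$.

\subsection{Estimates for words}

The next lemma is a quantitative form of the smoothness of holonomy under bunching \cite{PSW}. We state it in a form that also serves in Section \ref{S:smooth}.

\begin{lemma}\label{L:hol}
Let $\cW$ be a $\Z^d$-periodic foliation with uniformly $C^{r+2}$ leaves. Suppose that it is preserved by $G$, where $g\in Z_0$, and that $\norm{DG^k|_{T\cW}}\le Ce^{\nu|k|}$ with $\nu>0$. Suppose $\chi_j(g)=-\kappa<0$. Let $\phi_v$, $v\in E_j$, be homeomorphisms that permute the leaves and satisfy \eqref{E:equiv}, with $|\phi_vx-x|\le C|v|^\theta$ for $|v|\le1$.

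There is $A$, depending only on $r$ and $\theta$, such that if $A\nu<\kappa$, then $\phi_v$ is $C^r$ along the leaves. Its derivatives of orders $1,\dots,r$ are bounded by $C(2+|v|)^{A\nu/\kappa}$.
\end{lemma}

\begin{proof}
By the chain rule, the leafwise derivatives of $G^{\pm k}$ of order at most $r+1$ are bounded by $Ce^{A\nu k}$. Since $\phi_v=G^{-k}\phi_{M^kv}G^k$, it is enough to prove a uniform bound for $|v|\le1$.

Fix a leafwise ball $D$ of small radius $\varrho$, and choose $k$ with $e^{-\theta\kappa k}\asymp\varrho^{r+1}$. If $\nu/\kappa$ is small, then $e^{A\nu k}\le C\varrho^{-1/2}$, and $G^kD$ is small. For $y\in D$, the point $G^k\phi_vy=\phi_{M^kv}G^ky$ lies within $C\varrho^{r+1}$ of $G^ky$. Let $P$ be the nearest point projection onto the leaf containing $G^k\phi_vD$. It is uniformly $C^{r+1}$ near that leaf, and $|PG^ky-G^k\phi_vy|\le C\varrho^{r+1}$.

Hence $\phi_v$ is within $Ce^{\nu k}\varrho^{r+1}$ of $G^{-k}PG^k$ on $D$. The latter map is within $Ce^{A\nu k}\varrho^{r+1}$ of its Taylor polynomial of degree $r$. Campanato's criterion finishes the proof.
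\end{proof}

\begin{lemma}\label{L:words}
Let $R\ge2$ and $\omega\in\cN(\ell,R)$. With $A,\theta$ depending only on $L,\ell,r$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item $|\omega x-x-\sigma(\omega)|\le C\log R$ for all $x$.
\item If $\omega'$ is obtained by changing the vector of each leg by at most $t\le1$, then $|\omega x-\omega'x|\le CR^At^\theta$.
\item Along center leaves, the derivatives of $\omega$ of orders $1,\dots,r$ are $\preceq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat a leg with $v\in E^u$, provided that for (ii) we also prove H\"older continuity in $x$.

(i) Lemma \ref{L:Phi} gives $(\phi_vx-x)^{su}=v+O(1)$. The quantity $\Delta(v,x)=(\phi_vx-x)^c$ is bounded for $|v|\le1$, and it satisfies $\Delta(v,x)=L\Delta(L^{-1}v,F^{-1}x)+O(1)$. Iterate this $O(\log R)$ times.

(ii) Let $0<|v|\le1$, and let $k$ be maximal with $|L^kv|\le1$. Since $\phi_v=F^{-k}\phi_{L^kv}F^k$ and $F^{-1}$ contracts unstable leaves,
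\begin{equation}\label{E:short}
|\phi_vx-x|\le C|v|^\theta .
\end{equation}
If $|x-x'|\le t$, then some $y\in W^u(x')$ lies within $Ct^\theta$ of $\phi_vx$. Since $\Phi$ is H\"older, $\phi_vx'=\phi_{v'}y$ with $|v'|\le Ct^{\theta^2}$. So $\phi_v$ is uniformly H\"older for $|v|\le1$. For $|v|\le R$ we conjugate by $F^k$ with $k\le A\log R$, which costs a factor $R^A$.

(iii) Apply Lemma \ref{L:hol} to $W^c$, with $G=F^{-1}$ and $\nu=\beta$, to each component of $v$.
\end{proof}

In particular, let $h\in\cN(\ell,R)$ be a loop and let $|n|\le R$. Then $hT_n$ and its inverse have Lipschitz constant $\preceq1$ on center leaves, and
\begin{equation}\label{E:drift}
|hT_nx-x-n^c|\le C\log R .
\end{equation}

\subsection{Returns}

For a subgroup $\Lambda\le\Z^d$ of finite index, put
\[
\mathcal{Q}_R=\{m\in\Lambda:|m|\le R/2,\ |m^c|\le1\}.
\]
By van der Corput's form of Minkowski's theorem, $\#\mathcal{Q}_R\ge R^{d-c}/C=R^{c\gamma}/C$.

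\begin{lemma}\label{L:return}
For $x\in W$ and large $R$, there are $0\ne n\in\Lambda$ with $|n|\le R$ and a loop $h\in\cN(6,R)$ such that $|hT_nx-x|\preceq R^{-\gamma}$.
\end{lemma}

\begin{proof}
The points $T_mx$, $m\in\mathcal{Q}_R$, lie in a ball of radius $C\log R$ in $W\cong\R^c$. So two of them, $T_mx$ and $T_{m'}x$, are at distance $\preceq R^{-\gamma}$. Take $n=m'-m$ and $hT_n=T_m^{-1}T_{m'}$.
\end{proof}

\begin{lemma}\label{L:open}
Let $U\subset W$ be an open neighbourhood of $0$ invariant under $\cH$ and $F$. Suppose that each $T_nU$ equals $U$ or is disjoint from it. Then $\hat U=\cN U$ is open and homeomorphic to $E^{su}\times U$, and
\[
\Lambda=\{n:\hat U+n=\hat U\}=\{n:T_nU=U\}
\]
is a subgroup of finite index in $\Z^d$.
\end{lemma}

\begin{proof}
We have $\hat U=\{\psi_yz:y\in E^{su},\ z\in U\}$ and $(\hat U+n)\cap W=T_nU$. The group $\Lambda$ is $L$-invariant, and it is nonzero by Lemma \ref{L:return}. Since $L$ is irreducible, $\Lambda$ has finite index.
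\end{proof}

\section{Conjugacies for nilpotent holonomy}\label{S:conj}

We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}b^{-1}ab$, and we abbreviate $a^{\phi_u}$ to $a^u$. Let $X=\cN0+\Z^d$. We say that $f$ has \emph{nilpotent holonomy} if every commutator of two legs commutes with every leg at all points of $X$. A flat $f$ has nilpotent holonomy, because the normal subgroup $\cH$ then acts trivially on $X$.

\begin{lemma}\label{L:collect}
There is $\ell_1=\ell_1(d)$ with the following property. If every commutator of two legs commutes with every leg at all points of $\cN(\ell_1)0$, then $f$ has nilpotent holonomy. In that case $\cH$ commutes with $\cN$ on $X$, and each loop in $\cN(p,R)$ agrees on $X$ with a loop in $\cN(4d^2,Cp^2R^2)$.
\end{lemma}

\begin{proof}
Let $v,v'\in E^u$ and $w\in E^s$. We have $[\phi_{v+v'},\phi_w]=[\phi_v,\phi_w]^{v'}[\phi_{v'},\phi_w]$. So at points reached from $0$ by sufficiently few legs, $[\phi_v,\phi_w]$ is additive in $v$, and likewise in $w$. At such a point, $[\phi_{tv},\phi_w]=[\phi_v,\phi_{tw}]$ for rational $t$, and then for real $t$ by continuity.

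Fix bases $(e_j)$ of $E^u$ and $(e'_k)$ of $E^s$. For a matrix $t=(t_{jk})$, put $\zeta(t)=\prod_{j,k}[\phi_{e_j},\phi_{t_{jk}e'_k}]$. The relations above give, for every leg $\phi_u$,
\[
\phi_u\psi_y\zeta(t)0=\psi_{y+u}\zeta(t')0,
\]
where $t'-t$ is bilinear in $(u,y)$. This rewriting involves only words whose number of legs is bounded in terms of $d$, and we take $\ell_1$ larger than that bound.

By induction, every point of $\cN0$ has the form $\psi_y\zeta(t)0$, so it lies in $\cN(\ell_1)0$. Thus the relations hold on all of $X$. The same rewriting now turns a loop in $\cN(p,R)$ into $\zeta(t)$ on $X$, with $|t|\le Cp^2R^2$.
\end{proof}

The following inequality says that the linear center displacement is an almost Lipschitz function of the true one.

\begin{lemma}\label{L:lower}
Suppose that $f$ has nilpotent holonomy. If $|n|,|m|\le R$ and $h,h'\in\cN(\ell,R)$ are loops, then
\[
|n^c-m^c|\preceq|hT_n0-h'T_m0| .
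\]
\end{lemma}

\begin{proof}
Applying $(h'T_m)^{-1}$, we reduce to showing $|n^c|\preceq|T0|$ for $T=hT_n$ and $n\ne0$. Let $J=\lceil R^{d+1}\rceil$. By Lemma \ref{L:collect}, for $j\le J$ the map $T^j$ agrees on $X$ with $h_jT_{jn}$, where $h_j$ is a loop in $\cN(4d^2,R^A)$. Since $0$ and $T0$ lie in $X$,
\[
|T^{j+1}0-T^j0|=|h_jT_{jn}(T0)-h_jT_{jn}0|\preceq|T0| .
\]
Hence $|T^J0|\preceq J|T0|$. On the other hand, \eqref{E:drift} gives $|T^J0|\ge J|n^c|-C\log R$. By Lemma \ref{L:arith}(i) we have $J|n^c|\ge R/C$, so $|T^J0|\ge J|n^c|/2$ for large $R$.
\end{proof}

\begin{proposition}\label{P:nil}
If $f$ has nilpotent holonomy, then $f$ is flat.
\end{proposition}

\begin{proof}
Otherwise there is a nonconstant curve $\Gamma=\{h_t0:t\in[0,1]\}$, where the $h_t$ are loops in $\cN(4d^2,C)$. Consider the curves $T_n\Gamma=\{h_tT_n0\}$ for $n\in\mathcal{Q}_R$, with $\Lambda=\Z^d$. They lie in a ball of radius $C\log R$ in $W$. Each has diameter $\succeq1$, so each contains $\succeq R^\gamma$ points at mutual distance at least $R^{-\gamma}$. By Lemmas \ref{L:lower} and \ref{L:arith}(i), distinct curves are at distance $\succeq R^{-\gamma}$.

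We have found $\succeq R^{c\gamma+\gamma}$ points at mutual distance $\succeq R^{-\gamma}$ in a $c$-dimensional ball of radius $C\log R$. Comparing volumes gives $R^{c\gamma+\gamma}\preceq R^{c\gamma}$, which is false for large $R$.
\end{proof}

\begin{proposition}\label{P:conj}
If $f$ is flat, then there is a bi-H\"older homeomorphism $H$ of $\R^d$ such that $H-\mathrm{id}$ is periodic, $H^{su}=\Phi$, $H\phi_v=H+v$ for every leg, and $HG=MH$ for every $g\in Z_0$.
\end{proposition}

\begin{proof}
Put $p(n)=T_n0$. Flatness gives $T_mp(n)=p(m+n)$.

\emph{Step 1: a lattice of short returns.} By Lemma \ref{L:return} there is $0\ne e\in\Z^d$ with $|e|\le R$ and $|p(e)|\preceq R^{-\gamma}$. By Lemma \ref{L:lower}, $|e^c|\preceq R^{-\gamma}$. The vectors $e_j=L^je$, $0\le j<d$, satisfy the same bounds up to a constant, because $p(e_j)=F^jp(e)$. They generate a lattice $\Lambda_R\le\Z^d$ of full rank. Consider the norm
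\[
\norm{x}_R=\max\big(|x^{su}|/R,\ R^\gamma|x^c|\big),
\]
whose unit ball has volume independent of $R$. We have $\norm{e_j}_R\preceq1$ and $|\det(e_0,\dots,e_{d-1})|\ge1$. By Cramer's rule, the coordinates of any $x$ in the basis $(e_j)$ are $\preceq\norm{x}_R$.

A step by $\pm e_j$ from a point $k$ with $|k|\le R^A$ changes $p$ by $|T_kp(\pm e_j)-T_k0|\preceq R^{-\gamma}$. Therefore
\begin{equation}\label{E:upper}
|p(m)-p(m')|\preceq R^{-\gamma}\norm{m-m'}_R\qquad\text{for }m,m'\in\Lambda_R,\ |m|,|m'|\le R^2 .
\end{equation}

\emph{Step 2: density.} Triangulate the ball of radius $R$ in $E^c$ with mesh $R^{-\gamma}$. For each vertex $z$ choose $m(z)\in\Lambda_R$ with $\norm{m(z)-z}_R\preceq1$. Extend $z\mapsto p(m(z))\in W\cong E^c$ affinely over the simplices. By \eqref{E:upper}, the image of each simplex has diameter $\preceq R^{-\gamma}$. By \eqref{E:drift}, the extension is within $C\log R$ of the identity, so by degree theory its image contains the ball of radius $R/2$.

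Hence, for each $z$ in a fixed bounded subset of $W$ and each large $R$, there is $m_R(z)\in\Lambda_R$ with
\[
|p(m_R(z))-z|\preceq R^{-\gamma},\qquad|m_R(z)^{su}|\preceq R,\qquad|m_R(z)|\le R^2 .
\]
In particular the points $p(n)$ are dense in $W$.

\emph{Step 3: the conjugacy on $W$.} By Lemma \ref{L:lower}, $|m_R(z)^c-m_{R'}(z)^c|\preceq R^{-\gamma}$ for $R\le R'\le2R$. So $H^c(z)=\lim_Rm_R(z)^c$ exists, and $|H^c(z)-m_R(z)^c|\preceq R^{-\gamma}$. Lemma \ref{L:lower} and \eqref{E:upper} now give
\[
|H^c(z)-H^c(z')|\preceq|z-z'|+R^{-\gamma},\qquad|z-z'|\preceq|H^c(z)-H^c(z')|+R^{-\gamma} .
\]
Optimizing in $R$ shows that $H^c$ is injective and bi-H\"older on bounded sets. Lemma \ref{L:lower} also gives $H^c(p(n))=n^c$. By density, $H^cT_n=H^c+n^c$ and $H^cG=MH^c$ on $W$.

\emph{Step 4: extension.} The group $\cH$ fixes every $p(n)$. Hence it fixes $W$ pointwise and, being normal, all of $\R^d$. So all legs commute. Define
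\[
H(\psi_yz)=y+H^c(z),\qquad y\in E^{su},\ z\in W .
\]
Since $\psi_yz+n=\psi_{y+n^{su}}T_nz$, the map $H-\mathrm{id}$ is periodic. The other identities are immediate. The parametrization $(y,z)\mapsto\psi_yz$ is locally bi-H\"older by Lemmas \ref{L:Phi} and \ref{L:words}. Thus $H$ is injective and bi-H\"older. It is onto because it is at bounded distance from the identity.
\end{proof}

\section{Perturbations with two-dimensional center}\label{S:two}

In this section $c=2$. The overall scheme, an open accessibility class followed by an argument in the plane, comes from \cite{RH}. We give proofs that do not use an invariant volume.

\begin{lemma}\label{L:Oopen}
If $f$ is not flat, then $O$ is open in $W$.
\end{lemma}

\begin{proof}
Take a path of loops $h_t$ with $h_0=\mathrm{id}$ and $h_t0$ nonconstant. Let $t_0$ be the largest time such that $h_t0=0$ on $[0,t_0]$, and replace $h_t$ by $h_{t_0+t}h_{t_0}^{-1}$. Then the first time $t_\epsilon$ at which $|h_t0|=\epsilon$ tends to $0$ with $\epsilon$. By Lemma \ref{L:words}, the maps $h_t$ are bounded in $C^2$ on $W$ and tend to the identity as $t\to0$. So they tend to the identity in $C^1$ on compact sets.

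Fix a large integer $J$. For $s=j+s'\in[0,J]$, with $j$ an integer and $0\le s'<1$, put $a_s=h_{s't_\epsilon}h_{t_\epsilon}^j$ and $b_s=Fa_sF^{-1}$. These are continuous paths of loops. Let $e=h_{t_\epsilon}0/\epsilon$ and $D=D_0(F|_W)$. As $\epsilon\to0$,
\[
|\epsilon^{-1}a_sb_t0-se-tDe|\le2+2\norm{D}+o(1),\qquad s,t\in[0,J].
\]
Since $D$ has no real eigenvalue, the angle between $e$ and $De$ stays away from $0$ and $\pi$. If $J$ is large, degree theory shows that the points $a_sb_t0$ cover an open set. Finally, $\cH$ acts transitively on $O$ by homeomorphisms of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:acc}]
Suppose that $f$ is not flat. The sets $T_nO$ are $\cH$-orbits, so Lemma \ref{L:open} applies to $U=O$. Thus $\hat U=\cN0$ is open, path connected and invariant under a lattice $\Lambda$. Suppose that there is a point $x\in W\setminus O$.

Join $0$ to generators of $\Lambda$ by paths in $\hat U$. Using the $\Lambda$-translates of these paths, we can follow any circle in $E^c$ by a closed path in $\hat U$, within a distance independent of the circle. The projection $\psi_yz\mapsto z$ maps $\hat U$ to $O$ and moves the points of such a path by a bounded amount. Starting from a large circle, we obtain a closed curve $\Gamma\subset O$ that winds once around $x$. Let $\epsilon>0$ be the distance from $\Gamma$ to $W\setminus O$.

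Take $n\in\Lambda$ and $h$ from Lemma \ref{L:return}, and put
\[
x_j=T_{jn}x,\qquad x'_j=T_{jn}hT_nx,\qquad0\le j\le J=\lceil R^{d+1}\rceil .
\]
These points lie in $W\setminus O$, and $|x_j-x'_j|\preceq R^{-\gamma}$, which is less than $\epsilon$ for large $R$. Moreover $x'_j$ and $x_{j+1}$ lie in the same $\cH$-orbit, which is a path connected subset of $W\setminus O$. So $\Gamma$ winds once around $x_J$. But $|x_J|\ge R/C-C\log R\to\infty$, a contradiction. Hence $O=W$ and $\cN0=\R^d$, so $f$ is accessible.

Now let $g\in Z_0$ have $M=\mathrm{id}$. If $f$ is flat, then $G=\mathrm{id}$ by Proposition \ref{P:conj}. Otherwise $G$ commutes with $\cN$ by \eqref{E:equiv}, so it fixes $\cN0=\R^d$ pointwise. Thus $Z_0\to Z_*(f)$ is injective.
\end{proof}

\section{Perturbations with large centralizer}\label{S:large}

Here $c>0$ is arbitrary again. The map $D_0(F|_W)$ has $c$ distinct nonreal eigenvalues, and it commutes with $D_0(G|_W)$ for $g\in Z_0$. So $D_0G$ acts on each of its $c/2$ invariant planes as multiplication by a complex number, of modulus $e^{\lambda_j(g)}$. This defines a homomorphism $\lambda\colon Z_0\to\R^{c/2}$, and $|\lambda_j(f)|\le\beta$. We prove two criteria for flatness.

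\begin{proposition}\label{P:small}
There is a structural $\eta>0$ with the following property. Suppose that $g\in Z_0$, that $\chi(g)\ne0$ makes an angle at least $\pi/4$ with the line $\R\chi(f)$, and that $|\lambda(g)|\le\eta|\chi(g)|$. Then $f$ is flat.
\end{proposition}

\begin{proposition}\label{P:sink}
Let $\eta'>0$ be structural. If $g\in Z_0$ satisfies $\lambda_j(g)<-\eta'|\chi(g)|$ for all $j$, then $f$ is flat.
\end{proposition}

Together they give the main result of this section.

\begin{proposition}\label{P:rank}
If $\operatorname{rank}Z_*(f)>c/2$, then $f$ is flat.
\end{proposition}

\begin{proof}
Let $V\subset\R^N\times\R^{c/2}$ be the real span of the group $(\chi,\lambda)(Z_0)$. We regard $\chi$ and $\lambda$ as linear maps on $V$. Every vector of $V$ is within a bounded distance of this group. Since $\dim\chi(V)\ge c/2+1$, there is a subspace $V_1\subset V$ of dimension $c/2$ on which $\chi$ is injective, with values orthogonal to $\chi(f)$.

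Suppose that $|\lambda(a)|<\eta|\chi(a)|$ for some $a\in V_1$. Then an element of $Z_0$ approximating a large multiple of $a$ satisfies the hypotheses of Proposition \ref{P:small}.

Otherwise $\lambda\colon V_1\to\R^{c/2}$ is an isomorphism. So some $a\in V_1$ has $\lambda(a)=(-1,\dots,-1)$ and $|\chi(a)|\le\sqrt c/\eta$. Approximating a large multiple of $a$, we can apply Proposition \ref{P:sink} with $\eta'=\eta/(2\sqrt c)$.
\end{proof}

\subsection{Negative center exponents}

\begin{proof}[Proof of Proposition \ref{P:sink}]
Let $\mu=\min_j|\lambda_j(g)|$, and let $U\subset W$ be the basin of attraction of $0$ for $G|_W$. It is open and $F$-invariant. It is contractible, being an increasing union of open balls. On compact subsets of $U$, both $|G^kz|$ and $\norm{D_zG^k|_W}$ are at most $Ce^{-0.9\mu k}$.

Let $\omega$ be a product of a lattice translation and at most ten legs. By \eqref{E:equiv} and Lemma \ref{L:words}(iii), the Lipschitz constant of $G^k\omega G^{-k}$ on center leaves is at most
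\begin{equation}\label{E:sink}
Ce^{A\beta|\chi(g)|k}\le Ce^{0.1\mu k},\qquad k\ge0 .
\end{equation}
Hence any two points of $\omega U$ are forward asymptotic under $G$. The same holds for $\omega^{-1}$. So if $\omega U$ meets $U$, then $\omega U=U$. This applies in particular to $\omega=T_n$.

The group $\cH$ is generated by the loops $h=\psi_{y+v}^{-1}\phi_v\psi_y$. Scaling $y$ and $v$ gives a path $h_t$ from the identity to $h$. For $t'$ near $t$ we have $h_{t'}^{-1}h_t0\in U$, so $h_tU$ is locally constant in $t$. Thus $U$ is $\cH$-invariant.

By Lemma \ref{L:open}, $\hat U$ is contractible and invariant under a lattice $\Lambda$. The connected open set $\hat U/\Lambda\subset\R^d/\Lambda$ is then a $K(\Z^d,1)$, so its $d$-th homology is nonzero. A connected noncompact $d$-manifold has zero $d$-th homology. Hence $\hat U/\Lambda$ is the whole torus, and $U=W$.

Modulo $\Z^d$, every point has the form $\psi_yz$ with $y$ and $z$ in fixed compact sets. By \eqref{E:sink} we get $\norm{DG^k|_{E^c_f}}\le Ce^{-0.8\mu k}$ everywhere. Now let $h$ be any loop. Lemma \ref{L:words}(i) gives $|G^{-k}h0|=|G^{-k}hG^k0|\le Ck$. Therefore $|h0|\le Cke^{-0.8\mu k}$ for all $k\ge1$, and $h0=0$.
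\end{proof}

\subsection{Small center exponents}

We first compare $\lambda$ with the linear center exponents.

\begin{lemma}\label{L:compare}
If $E_i\subset E^c$ and $g\in Z_0$, then $|\chi_i(g)|\le A|\lambda(g)|$.
\end{lemma}

\begin{proof}
Let $\nu>|\lambda(g)|$. Lemma \ref{L:return} gives a point $x=hT_n0$ with $0<|n|\le R$ and $|x|\le R^{-\gamma/2}$. For $k=\lfloor\gamma\log R/(3\nu)\rfloor$ and large $R$ we have $|G^kx|\le1$. Also $G^kx=h'T_{M^kn}0$, where all legs have length at most $R^C$. By \eqref{E:drift} and Lemma \ref{L:arith}(i),
\[
e^{k\chi_i(g)}R^{-d}\le C|M^kn^c|\le C\log R .
\]
Letting $R\to\infty$ gives $\chi_i(g)\le3d\nu/\gamma$. Now apply this to $g^{-1}$ as well.
\end{proof}

For the rest of this section we assume the hypotheses of Proposition \ref{P:small}.

\begin{lemma}\label{L:split}
If $\eta$ is small, then there is a splitting $E^{su}=E_I\oplus E_{\II}$ into nonzero sums of spaces $E_i$ with the following property. For each structural $\ell_0$, and all legs $\phi_v,\phi_w$ with $v\in E_I$ and $w\in E_{\II}$,
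\begin{equation}\label{E:commute}
\phi_v\phi_wx=\phi_w\phi_vx\qquad\text{for all }x\in\cN(\ell_0)0+\Z^d .
\end{equation}
The bound on $\eta$ does not depend on $\ell_0$.
\end{lemma}

\begin{proof}
Put $S=|\chi(g)|$. For $E_i\subset E^{su}$, consider the slope $t_i=\chi_i(g)/\chi_i(f)$. By Lemma \ref{L:compare}, the vector $(\chi_i(g))_{E_i\subset E^{su}}$ is at distance at least $S/2$ from $\R\chi(f)$. So $\max t_i-\min t_i\ge S/A$, while $|t_i|\le AS$.

The hypotheses are unchanged if we replace $g$ by a large power. We may therefore assume that there is an integer $t$ with slopes on both sides of it and $|t_i-t|\ge S/A$ for all $i$. Let $E_I$ be the sum of the $E_i$ with $t_i>t$, and let $E_{\II}$ be the sum of those with $t_i<t$. Replace $g$ by $gf^{-t}$, keeping the value of $S$. Now $|\chi(g)|\le AS$ and $|\lambda(g)|\le(\eta+A\beta)S$. The matrix $M$ contracts $E_I\cap E^s$ and $E_{\II}\cap E^u$ by at least the factor $e^{-S/A}$. The matrix $M^{-1}$ does the same for $E_I\cap E^u$ and $E_{\II}\cap E^s$.

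Two stable legs commute, and so do two unstable legs. After possibly inverting $g$, we may thus assume that $M$ contracts both $v$ and $w$. Let $\omega\in\cN(\ell_0)$ and $z=[\phi_v,\phi_w]^\omega0\in W$. With $\omega_k=G^k\omega G^{-k}$, we have
\[
G^kz=\omega_k^{-1}[\phi_{M^kv},\phi_{M^kw}]\omega_k0 .
\]
By \eqref{E:short} and Lemma \ref{L:words}(iii), $|G^kz|\le Ce^{(A'\beta-\theta/A)Sk}$, where only $A'$ depends on $\ell_0$. If $\eta<\theta/(2A)$, this decay is faster than any eigenvalue of $D_0(G|_W)$ allows for a nonzero orbit. Hence $z=0$.
\end{proof}

Below we use \eqref{E:commute} only for words with a structurally bounded number of legs, and we take $\ell_0$ above all of these bounds. An \emph{$I$-leg} is a leg $\phi_v$ with $v\in E_I$. An \emph{$I$-loop} is a loop made of $I$-legs. The roles of $I$ and $\II$ are symmetric.

The next lemma is the main step. It shows that conjugation by an $I$-leg is tangent to the identity to high order on $I$-loops.

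\begin{lemma}\label{L:jet}
Fix structural $\ell$ and $r\ge1$, and any $R_0\ge1$. If $h$ is an $I$-loop with at most $\ell$ legs, $\phi_u$ is an $I$-leg, and all lengths are at most $R_0$, then
\[
|h^u0-h0|\le C|h0|^r .
\]
\end{lemma}

\begin{proof}
Treating the components of $u$ one after another, we may assume that $u\in E_i$ for a single $i$. It is enough to show that, for large $R$, the bound $|h0|\le1/R$ implies $|h^u0-h0|\le CR^{-r}$.

\emph{Step 1: one good vector.} Let $D$ be the dimension of the space of $(2r+1)$-jets at $0$ of maps $\R^c\to\R^c$, and let $B_0=(r+3)D$. Let $B$ be a structural constant, to be fixed in Step 2. We claim that there is $\delta\in E_i$, with $1\le|\delta|\le R^{B_0}$, such that
\begin{equation}\label{E:delta}
|k^{\pm\delta}0-k0|\preceq R^{-r-1}
\end{equation}
for every $I$-loop $k\in\cN(\ell+2,R^B)$ with $|k0|\le R^{-3/4}$.

Fix a unit vector $e\in E_i$, and let $B_1$ be a large structural constant. We apply Lemma \ref{L:arith}(ii) to a summand of $E_{\II}$. For each integer $1\le j\le R^{B_0}$, it gives $n_j\in\Z^d$ with
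\[
|n_j^I-je|\le R^{-B_1},\qquad|n_j^c|\le1,\qquad|n_j|\le R^A .
\]
The maps $S_n=\psi_{n^{\II}}^{-1}\tau_n\psi_{n^I}^{-1}$ preserve $W$. By Lemma \ref{L:words}, for $n=n_j$ the value $|S_n0|$ and the derivatives of $S_n|_W$ up to order $2r+2$ are $\preceq1$. In particular they are at most $R$.

By the pigeonhole principle, there are $m=n_j$ and $n=n_{j'}$ with $j\ne j'$ such that the $(2r+1)$-jets of $S_m$ and $S_n$ at $0$ differ by at most $R^{-r-1}$. By Taylor's formula, $\Psi=S_m^{-1}S_n$ satisfies
\[
|\Psi z-z|\preceq R^{-r-1}\qquad\text{for }z\in W,\ |z|\le R^{-1/2} .
\]
By \eqref{E:commute}, $\Psi$ acts on the relevant points as $\omega=\psi_{m^I}\psi_{n^I}^{-1}$ followed by $\II$-legs and a translation. These last factors commute with $k$, so
\[
\Psi k^\omega0=k\Psi0 .
\]
Both $k\Psi0$ and $\Psi k0$ are at distance $\preceq R^{-r-1}$ from $k0$. Applying $\Psi^{-1}$ gives $|k^\omega0-k0|\preceq R^{-r-1}$.

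Put $\delta=(j-j')e$. If $B_1$ is large in terms of $B,B_0,\ell,r$, then Lemma \ref{L:words}(ii) gives $|k^\omega0-k^\delta0|\le CR^{-r-1}$. This proves \eqref{E:delta} for $+\delta$. Exchanging $m$ and $n$ proves it for $-\delta$.

\emph{Step 2: all vectors.} Let $B_2=r/\theta$, where $\theta$ is the exponent in Lemma \ref{L:words}(ii) for $\ell+2$ legs. For every $j$, the vectors $L^j\delta,\dots,L^{j+\dim E_i-1}\delta$ form a basis of $E_i$ of bounded shape. So we can halve any nonzero vector of $E_i$ by subtracting boundedly many vectors $\pm L^j\delta$ of comparable length. Repeating this, we write
\[
u=u_1+\dots+u_P+u',\qquad P\le C\log R,\qquad|u'|\le R^{-B_2}.
\]
Here the partial sums are at most $CR_0$, and each $u_p$ equals $\pm L^j\delta$ with $|j|\le A\log R$. This $A$ depends only on $L$, $B_0$ and $B_2$.

Let $k\in\cN(\ell+2,CR_0)$ be an $I$-loop with $|k0|\le2/R$. For $j$ in this range, $F^{\pm j}$ has Lipschitz constant $\preceq1$ on $W$. So $|F^{-j}kF^j0|\le R^{-3/4}$. We fix $B$ so large that $F^{-j}kF^j\in\cN(\ell+2,R^B)$. Applying \eqref{E:delta} to this loop and conjugating back, we get
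\[
|k^{\pm L^j\delta}0-k0|\preceq R^{-r-1} .
\]
We apply this in turn to $k=h^{u_1+\dots+u_p}$ for $p=0,\dots,P-1$. The total error is $\preceq R^{-r-1}$, so the condition $|k0|\le2/R$ is maintained. By Lemma \ref{L:words}(ii), the remainder $u'$ contributes at most $CR^{-r}$.
\end{proof}

\begin{lemma}\label{L:exact}
Fix a structural $\ell$. If $h$ is an $I$-loop with at most $\ell$ legs and $\phi_u$ is an $I$-leg, then $h^u0=h0$.
\end{lemma}

\begin{proof}
Let $K$ be a large integer. Let $h_j$ be the loop $h$ with the vectors of all legs multiplied by $j/K$, and put
\[
k_j=h_j^{-1}h_{j+1},\qquad D_j=h_j^{-1}h_j^u,\qquad a_j=|D_j0| .
\]
By Lemma \ref{L:words}, $|k_j0|\le CK^{-\theta}$, with $\theta\le1$ structural. Choose $r>2/\theta$. We have
\[
D_{j+1}=D_j^{k_j}\cdot k_j^{-1}k_j^u .
\]
Lemma \ref{L:jet} gives $|k_j^{-1}k_j^u0|\le CK^{-r\theta}$. Applied once for each leg of $k_j$, it also gives $|D_j^{k_j}0|\le a_j+Ca_j^r$. Hence
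\[
a_{j+1}\le a_j+Ca_j^r+CK^{-r\theta},\qquad a_0=0 .
\]
For large $K$, induction gives $a_j\le2CjK^{-r\theta}\le K^{-\theta}$ for all $j\le K$. Since $a_K=|h^{-1}h^u0|$ does not depend on $K$, it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:small}]
Let $h$ be a commutator of two legs, and let $\omega\in\cN(\ell_1+1)$. Split every leg into its $I$-part and its $\II$-part. By \eqref{E:commute}, at the relevant points we may write $h=h_Ih_{\II}$ and $\omega=\omega_I\omega_{\II}$, with the $I$-factors commuting with the $\II$-factors.

Removing the legs of $\omega_I$ one at a time by Lemma \ref{L:exact}, we get $h_I^{\omega_I}0=h_I0$. The same holds for $\II$. Therefore
\[
h^\omega0=h_I^{\omega_I}h_{\II}^{\omega_{\II}}0=h_I^{\omega_I}h_{\II}0=h_{\II}h_I^{\omega_I}0=h0 .
\]
For $\omega\in\cN(\ell_1)$ and any leg $\phi_u$, this gives $h\phi_u\omega0=\phi_u\omega h0=\phi_uh\omega0$. By Lemma \ref{L:collect}, $f$ has nilpotent holonomy. By Proposition \ref{P:nil}, it is flat.
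\end{proof}

\section{Smooth conjugacies}\label{S:smooth}

Let $f$ be flat. Let $H$ be the conjugacy from Proposition \ref{P:conj}, and let $\theta$ be a H\"older exponent of $H^{\pm1}$. We extend the legs to an action of $\R^d$ by
\[
\phi_vx=H^{-1}(Hx+v).
\]
For a sum $E$ of spaces $E_i$, let $\cW_E$ be the foliation by orbits of $E$. It is invariant under $Z_0$ and under all $\phi_v$. For $E=E^u,E^s,E^c$ we recover $W^u,W^s,W^c$. We call $E$ \emph{smooth} if $\cW_E$ has uniformly $C^\infty$ leaves. For $g\in Z_0$, put $\chi_E(g)=\max_{E_i\subset E}|\chi_i(g)|$.

\subsection{Regularity along invariant foliations}

\begin{lemma}\label{L:growth}
Suppose that $\cW_E$ has uniformly $C^2$ leaves. If $g\in Z_0$ and $\nu>\chi_E(g)/\theta$, then $\norm{DG^k|_{T\cW_E}}\le Ce^{\nu|k|}$.
\end{lemma}

\begin{proof}
By symmetry we consider only $k>0$. Let $\nu_0=\lim_k\frac1k\log\sup\norm{DG^k|_{T\cW_E}}$, and suppose that $\theta\nu_0>\chi_E(g)$. By submultiplicativity, the supremum is at least $e^{\nu_0k}$ for every $k$. For any $\epsilon>0$, the leafwise second derivatives of $G^k$ are at most $Ce^{2(\nu_0+\epsilon)k}$.

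By Taylor's formula, for large $k$ there are points $x,y$ in one leaf with $|x-y|\le e^{-(\nu_0+3\epsilon)k}$ and $|G^kx-G^ky|\ge\frac12e^{-3\epsilon k}$. On the other hand, the conjugacy gives $|G^kx-G^ky|\le Ce^{\theta(\chi_E(g)-\theta\nu_0)k}$. For small $\epsilon$ this is a contradiction.
\end{proof}

\begin{lemma}\label{L:leafsmooth}
Let $E$ be smooth. Suppose that, for some $j$, there are elements $g\in Z_0$ with $\chi_j(g)\ne0$ and $\chi_E(g)/|\chi_j(g)|$ arbitrarily small. Then $H$ is uniformly $C^\infty$ along $\cW_E$, and its derivative maps $T\cW_E$ isomorphically onto $E$.
\end{lemma}

\begin{proof}
Fix any $r\ge1$ and $\epsilon>0$. By Lemmas \ref{L:growth} and \ref{L:hol}, applied to $g$ or $g^{-1}$, the leafwise derivatives of $\phi_v$ up to order $r+1$ are at most $C(2+|v|)^\epsilon$ for $v\in E_j$. Let $\varphi=(H-\mathrm{id})\circ H^{-1}$, which is periodic and H\"older. Then
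\[
H(x)=(\phi_vx-v)+\varphi(Hx+v).
\]
Average this over $v\in Q_R\subset E_j$. By Lemma \ref{L:arith}(ii), the second term becomes a constant plus $O(R^{-\kappa})$, with $\kappa$ independent of $r$ and $\epsilon$. On a leafwise ball of radius $\varrho$, the first term is within $CR^\epsilon\varrho^{r+1}$ of a polynomial of degree $r$. Take $R=\varrho^{-(r+1)/\kappa}$ and $\epsilon$ small. Campanato's criterion shows that $H$ is uniformly $C^r$ along the leaves.

The set where the leafwise derivative of $H$ is singular is closed, and it is invariant under $\Z^d$ and under $\phi_v$ for $v\in E_j$. Since $E_j$ is dense in $\T^d$, this set is empty or everything. By Sard's theorem it is not everything.
\end{proof}

Lemma \ref{L:growth} shows that $DF^{\pm k}$ grows subexponentially on $E^c_f$. By Theorem \ref{T:HPS}, the leaves of $W^c$ and $W^{cs}$ are uniformly $C^\infty$. Lemma \ref{L:leafsmooth}, with $g=f$, now shows that $H$ is a $C^\infty$ diffeomorphism on each center leaf.

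\subsection{Splitting the unstable foliation}

We use the following facts from \cite[Section 2.2 and Claim 3.1]{Sa}. Let $m>0$ be a Lyapunov exponent of $L$, let $E^m$ be its Lyapunov space, and let $\Phi^m$ be the corresponding component of $\Phi$. There is a dominated splitting $E^u_f=\bigoplus_mE^m_f$. Each $E^m_f$ is tangent to a $Z_0$-invariant foliation $W^m$ with uniformly $C^{1+\alpha}$ leaves. On these leaves $\Phi^m$ is locally bi-H\"older, with uniform constants and an exponent $\theta_1$ that tends to $1$ as $f\to L$ in $C^1$. The number $\alpha$ is a H\"older exponent of the dominated splitting, so it is structural. We may therefore assume that $(1+\alpha)\theta_1^2>1$.

The next argument is in the spirit of Gogolev's theorem \cite{Go} on H\"older conjugates of Anosov maps.

\begin{lemma}\label{L:hyp}
Let $E\subset E^u$ be smooth, and let $g\in Z_0$ satisfy $\chi_i(g)\ne0$ for all $E_i\subset E^u$. Write $E=E^-\oplus E^+$, where $M$ contracts $E^-$ and expands $E^+$. Then $E^-$ and $E^+$ are smooth, and their foliations are transverse inside the leaves of $\cW_E$.
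\end{lemma}

\begin{proof}
We first show that no nonzero $v\in E^u_f(x)$ has a bounded orbit under $DG$. We may assume that $v\in E^m_f(x)$. Suppose that the vectors $v_k=DG^kv$, $k\in\Z$, are bounded, and put $x_k=G^kx$. For small $t>0$, choose $y_k\in W^m(x_k)$ with $y_k=x_k+tv_k+O(t^{1+\alpha})$. Then $|Gy_k-y_{k+1}|\le Ct^{1+\alpha}$. So the bounded sequence $z_k=\Phi^m(y_k)-\Phi^m(x_k)$ satisfies
\[
|Mz_k-z_{k+1}|\le Ct^{(1+\alpha)\theta_1}.
\]
Since $M$ is hyperbolic on $E^m$, it follows that $|z_0|\le Ct^{(1+\alpha)\theta_1}$. But $|z_0|\ge t^{1/\theta_1}/C$, which is a contradiction for small $t$.

The map $g$ is transitive, being conjugate to an ergodic automorphism. Hence the cocycle $Dg|_{T\cW_E}$ is uniformly hyperbolic. Inside the leaves of $\cW_E$, the Hadamard--Perron theorem gives transverse local stable and unstable manifolds that are uniformly $C^\infty$. They consist of the points whose forward, respectively backward, orbit stays near that of the base point. By the conjugacy, they are open pieces of the leaves of $\cW_{E^-}$ and $\cW_{E^+}$.
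\end{proof}

\begin{proof}[Proof of Theorem \ref{T:flat}]
Only the last assertion remains to be proved. By Proposition \ref{P:conj}, $Z_0$ embeds in $Z_{\rm Aut}(L)$. So if $Z^\infty(f)$ is not virtually trivial, then some $g\in Z_0$ has $\chi(g)\notin\R\chi(f)$.

For $E_i\subset E^u$, let $t_i=\chi_i(g)/\chi_i(f)$. Let $E^{=t}$, $E^{<t}$ and $E^{\le t}$ be the sums of the $E_i\subset E^u$ with $t_i=t$, $t_i<t$ and $t_i\le t$. We have
\[
\chi_i(g^pf^{-q})=p\big(\chi_i(g)-\tfrac qp\chi_i(f)\big).
\]
Fix $t\in\{t_i\}$. Apply Lemma \ref{L:hyp} to $g^pf^{-q}$, first with $q/p$ slightly above $t$ and then with $q/p$ slightly below $t$. It shows that $E^{\le t}$, $E^{<t}$ and $E^{=t}$ are smooth, and that the foliations of the last two are transverse inside that of the first.

There is an index $j$ with $\chi_j(g)\ne t\chi_j(f)$. Letting $q/p\to t$, we see that Lemma \ref{L:leafsmooth} applies to $E^{=t}$. By Journ\'e's lemma and induction on $t$, the map $H$ is uniformly $C^\infty$ along $W^u$. Reversing time gives the same along $W^s$. Two more applications of Journ\'e's lemma, first in the leaves of $W^{cs}$ and then in $\R^d$, show that $H$ is $C^\infty$.

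The image of $DH$ contains $E^c$, every $E^{=t}$, and their stable counterparts. So $DH$ is invertible, and $H$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rank}]
Combine Proposition \ref{P:rank} with Theorem \ref{T:flat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Let $\tilde\rho$ be the perturbed action. Let $L=\rho(a_0)$ and $f=\tilde\rho(a_0)$, and normalize so that $f(0)=0$. Each generator sends $0$ to a nearby fixed point of $f$, so it fixes $0$. Thus $\tilde\rho(\Z^k)\subset Z_0$.

Suppose first that some $\rho(a)$ is hyperbolic on $E^c$. Then $\rho(a+ja_0)$ is hyperbolic for large $j$, and $\tilde\rho$ contains an Anosov element. Since $L$ is irreducible, $\rho$ has no rank one factor. By \cite{RHW}, $\tilde\rho$ is $C^\infty$-conjugate to an affine action with linear part $\rho$. That action has a common fixed point, so it is conjugate to $\rho$ by a translation.

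Otherwise $\rho$ is isometric on $E^c$, by Lemma \ref{L:arith}(iii). Fix $a$ such that $\chi(\rho(a))$ is nonzero and makes an angle at least $\pi/4$ with $\R\chi(L)$. The number $|\lambda(\tilde\rho(a))|$ tends to $0$ with the $C^1$-size of the perturbation. So $f$ is flat by Proposition \ref{P:small}. The map $H$ of Proposition \ref{P:conj} conjugates $\tilde\rho$ to $\rho$, and it is a $C^\infty$ diffeomorphism by Theorem \ref{T:flat}.
\end{proof}

\appendix
\section{Arithmetic of irreducible automorphisms}\label{S:app}

\begin{proof}[Proof of Lemma \ref{L:arith}]
(i) By irreducibility, $\det(n,Ln,\dots,L^{d-1}n)$ is a nonzero integer. In an eigenbasis, its absolute value is a Vandermonde constant times $\prod_i|n^i|^{\dim E_i}$. So this product is at least $1/C$, and both bounds follow.

(ii) By (i) for the transpose of $L$, the restriction to $E_j$ of the functional $\langle k,\cdot\rangle$, $0\ne k\in\Z^d$, has norm at least $|k|^{-d}/C$. So the average of $e^{2\pi i\langle k,\cdot\rangle}$ over $y+Q_R$ is at most $C|k|^d/R$. Approximating $\varphi$ by its Fej\'er mean of degree $K$ gives a total error of at most $C\norm{\varphi}_\theta(K^{-\theta/2}+K^{2d}/R)$. Take $K=R^{1/(4d)}$. For the density statement, apply this to the function $\max(0,t-\operatorname{dist}(\cdot,x))$, whose integral is at least $t^{d+1}/C$.

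(iii) Write $M=P(L)$ with $P\in\mathbb{Q}[t]$. On the center plane with eigenvalue $z$, the element $P(L)P(L^{-1})-\mathrm{id}$ of the field $\mathbb{Q}[L]$ acts as the scalar $|P(z)|^2-1$. This element is either zero or invertible.
\end{proof}

\end{document}
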